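\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title{Existence of smooth compactly supported time-periodic and quasi-periodic solutions of the 3D ideal MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
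\maketitle

\begin{abstract}
We prove that the unforced equations of ideal magnetohydrodynamics in $\RR^3$ have breathers: smooth, non-stationary, time-periodic solutions supported in a fixed compact set. We also obtain invariant tori of every dimension, with prescribed frequencies and with support in any given open set. To our knowledge, these are the first smooth non-stationary periodic or quasi-periodic solutions of finite energy in the whole space. More generally, a ball of fluid containing an arbitrary divergence-free magnetic field can be carried along any trigonometric polynomial path while the fluid stays at rest outside a bounded set. The main ingredient is a pair of exact steady states in which a toroidal magnetic shell separates rigidly rotating fluid from fluid at rest.
\end{abstract}

\tableofcontents

\section{Introduction}

An inviscid, incompressible and perfectly conducting fluid is governed by the equations of ideal magnetohydrodynamics (MHD),
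\begin{equation}\label{mhd}
\begin{cases}
\pa_t u+u\cdot\nabla u-B\cdot\nabla B+\nabla p=0,\\
\pa_t B+u\cdot\nabla B-B\cdot\nabla u=0,\\
\Div u=\Div B=0,
\end{cases}
\qquad (t,x)\in\RR\times\RR^3 .
\end{equation}
Here $u$ is the velocity, $B$ is the magnetic field and $p$ is the total pressure. We call a solution \emph{compactly supported} if $(u,B,p)$ vanishes outside a compact subset of $\RR^3$ that does not depend on $t$. We call it \emph{quasi-periodic} with frequency vector $\omega\in\RR^N$ if it has the form $X(\omega t,x)$ for a smooth function $X$ on $\TT^N\times\RR^3$, where $\TT=\RR/2\pi\ZZ$.

Compactly supported steady states are plentiful, because $(w,w,0)$ solves \eqref{mhd} for every divergence-free field $w(x)$ \cite{Chandrasekhar}. Periodic solutions are also easy to find when the geometry provides the recurrence. For example, an Alfv\'en wave can go around a periodic box, and a force-free field can turn with the fluid in a spherical container. In the whole space nothing brings a disturbance back, and the nonlocal pressure in general sets the distant fluid in motion at once. This leads to the following problem.

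\begin{question}\label{question}
Does \eqref{mhd} have smooth finite-energy solutions that are periodic or quasi-periodic in time but not stationary? Can they be compactly supported?
\end{question}

Both answers are positive, even in arbitrarily small neighborhoods of the state of rest.

\begin{theorem}\label{thmA}
Let $T>0$ and let $O\subset\RR^3$ be a nonempty open set. There is a sequence of $C^\infty$ solutions $(u_n,B_n,p_n)$ of \eqref{mhd}, all supported in one compact subset of $O$, that have least period $T$ and tend to zero in $C^k(\RR\times\RR^3)$ for every $k$.
\end{theorem}

\begin{rem}
The same fields, with density $1$, solve the full compressible ideal MHD system. See Corollary~\ref{compressible}.
\end{rem}

The solutions in Theorem~\ref{thmA} rotate uniformly about an axis. The next result produces much more general motions. We write $\BB_R$ for the open ball of radius $R$ centered at the origin.

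\begin{theorem}\label{thmB}
Let $R>0$, let $w\in C_c^\infty(\BB_R;\RR^3)$ be divergence-free, and let
\[
c(t)=\sum_{j=1}^N\big(a_j\cos\omega_jt+b_j\sin\omega_jt\big),\qquad a_j,b_j\in\RR^3,\quad \omega_j\in\RR .
\]
There is a $C^\infty$ compactly supported solution of \eqref{mhd}, quasi-periodic with frequency vector $\omega$, such that
\[
u(t,x)=c'(t)+w(x-c(t)),\qquad B(t,x)=w(x-c(t))\qquad\text{for } |x-c(t)|<R .
\]
Moreover, for each $T>0$ one can choose $c$ and $w$ so that the solution has least period $T$ and $\|u(t)\|_{L^\infty}$ is not constant. Such a solution is not a fixed profile moved by Euclidean isometries.
\end{theorem}

\begin{theorem}\label{thmC}
Let $N\ge1$, let $\omega\in\RR^N$ have nonzero components, and let $O\subset\RR^3$ be a nonempty open set. There is $X=(u,B,p)\in C_c^\infty(\TT^N\times O)$ with the following properties.
\begin{itemize}
\item[(a)] $X(\theta+\omega t,x)$ solves \eqref{mhd} for every $\theta\in\TT^N$.
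\item[(b)] The map $\theta\mapsto(u,B)(\theta,\cdot)$ is a smooth embedding of $\TT^N$ into $H^k(\RR^3)$ for every $k\geq 0$.
\item[(c)] For some $\lambda>0$, a ball of fluid is translated rigidly along a translate of the path
\[
t\mapsto\lambda\sum_{j=1}^N\big(\cos(\theta_j+\omega_jt),\,\sin(\theta_j+\omega_jt),\,0\big).
\]
\end{itemize}
\end{theorem}

\begin{rem}
No Diophantine or smallness condition is imposed on $\omega$. By (c), the same fluid particles feel all $N$ frequencies, so for rationally independent $\omega_j$ and $N\ge2$ the solution is not a sum of periodic solutions with disjoint supports. Since $O$ is arbitrary, Theorems~\ref{thmA} and~\ref{thmC} hold in every bounded domain with the usual boundary conditions $u\cdot n=B\cdot n=0$.
\end{rem}

Breathers also exist in the presence of a uniform magnetic field.

\begin{theorem}\label{thmD}
There is a $C^\infty$ solution of \eqref{mhd} such that
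\[
(u,B-e_3)(t,x)=V(t,x+te_3),
\]
where $V$ is periodic and non-constant in $t$ and is supported in a fixed compact set. This solution is not asymptotic in $L^2$, as $t\to+\infty$ or as $t\to-\infty$, to any solution of the linear Alfv\'en system $\pa_tu=\pa_3b$, $\pa_tb=\pa_3u$.
\end{theorem}

\begin{rem}
All our solutions have $B\not\equiv0$. We do not settle the analogue of Question~\ref{question} for the 3D Euler equations.
\end{rem}

\subsection{Compactly supported and recurrent solutions of ideal fluid equations}

Gavrilov \cite{Gavrilov} discovered smooth compactly supported steady Euler flows in $\RR^3$. After changing the sign of the pressure, they are also solutions of \eqref{mhd} with $u=0$. Constantin--La--Vicol \cite{CLV} recovered these flows from an overdetermined Grad--Shafranov equation by a hodograph transformation. The underlying local solutions are the isodynamic equilibria of Palumbo \cite{Palumbo}. Other compactly supported steady flows were found by Dom\'inguez-V\'azquez--Enciso--Peralta-Salas \cite{DEP} in the piecewise smooth class and by Enciso--Fern\'andez \cite{EF} in the smooth class. At low regularity, Faraco--Lindberg--Sz\'ekelyhidi \cite{FLS} used convex integration to build bounded weak solutions of \eqref{mhd} with compact support in space and time. These can be repeated periodically, but they do not conserve energy.

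Most work on smooth recurrent solutions concerns the Euler equations. Crouseilles--Faou \cite{CF} obtained quasi-periodic solutions on $\TT^2$ by placing compactly supported vortices in strips where a shear flow is uniform. Enciso--Peralta-Salas--Torres de Lizaur \cite{EPT} extended this to $\TT^3$ and to even-dimensional tori. In the plane, Enciso--Fern\'andez--Ruiz \cite{EFR} used a localized rigid rotation to obtain uniformly rotating flows with compactly supported velocity. The idea of inserting one solution into a rigidly moving region of another, which we use throughout, comes from these papers. By KAM methods, Baldi--Montalto \cite{BM} treated the forced Euler equations on $\TT^3$, and Berti--Hassainia--Masmoudi \cite{BHM} treated planar vortex patches. In $\RR^3$, Garc\'ia--Hassainia--Hmidi \cite{GHH} constructed leapfrogging vortex rings, which are periodic up to a translation. Heslin--Preston \cite{HP} gave explicit non-stationary Euler flows with trigonometric time dependence, and they name ideal MHD as a direction for further work.

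Near a uniform magnetic field, recurrence is excluded for small smooth localized data. Bardos--Sulem--Sulem \cite{BSS} proved that such perturbations exist globally and become linear Alfv\'en waves; see also \cite{CL,HXY,WZ}. Theorem~\ref{thmD} shows that a description of the long-time behavior of large data has to include breathers in addition to traveling waves.

\subsection{Structure of the proofs}

Let $Jx=e_3\times x$. In the plane, a rigid rotation can be cut off by any radial function. In space this fails: an axisymmetric field $\Omega\,Jx$ is a steady Euler flow only if $\Omega^2$ is independent of $x_3$. We use the Lorentz force to balance the part of the centrifugal force that is not a gradient. The argument has four parts.

\begin{itemize}
\item[1)] We find an axisymmetric function $\varphi$ with nested toroidal level sets, on each of which $|\nabla\varphi|^2$ and the Grad--Shafranov operator $\Delta^*\varphi$ are quadratic polynomials in $r^2$. We use the hodograph method of \cite{CLV}. The polynomials there are of degree one in $r^2$, and the additional coefficient is what allows the angular velocity to vary across the tori.
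\item[2)] We cut off in $\varphi$. Depending on one sign, this gives a \emph{rotor}, which turns rigidly inside a solid torus and is at rest outside a larger one, or an \emph{anti-rotor}, which is at rest inside and turns rigidly outside. A magnetostatic field placed in the core of a rotor yields Theorem~\ref{thmA}.
\item[3)] Translating a rigid rotation along a circle, at its own angular velocity, leaves it unchanged. Hence a thin anti-rotor can move along a circle inside the core of a rotor. Its cavity is then translated without being rotated, so there is no Coriolis force in it, and it can hold any compactly supported solution that fits.
\item[4)] In particular, the cavity can hold another such device, with any axis and any frequency. Every trigonometric polynomial is a sum of circular motions, and Theorems~\ref{thmB} and~\ref{thmC} follow by induction.
\end{itemize}

Apart from elementary facts, the only result we quote is Gavrilov's theorem. It is used only for Theorem~\ref{thmA} and Corollary~\ref{compressible}.

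\subsection{Organization of the paper}

Section~\ref{setting} collects the symmetries of \eqref{mhd} and the equation for axisymmetric steady states. In Section~\ref{steady} we build the rotor and the anti-rotor and prove Theorem~\ref{thmA}. Theorems~\ref{thmB}, \ref{thmC} and~\ref{thmD} are proved in Section~\ref{moving}. The Appendix contains a lemma on the smoothness of a square root.

\section{Symmetries and reduced equations}\label{setting}

The system \eqref{mhd} is invariant under translations and rotations of $\RR^3$. If $X=(u,B,p)$ is a solution, then so are
\begin{align}
&\big(\lambda u(t,x/\lambda),\ \lambda B(t,x/\lambda),\ \lambda^2p(t,x/\lambda)\big), &&\lambda>0,\label{dilation}\\
&\big(\nu u(\nu t,x),\ \nu B(\nu t,x),\ \nu^2p(\nu t,x)\big), &&\nu\in\RR,\label{amplitude}
\end{align}
and, for any smooth curve $c:\RR\to\RR^3$, the generalized Galilean transform
\begin{equation}\label{galilei}
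\mathcal G_cX:=\big(u(t,x-c)+c',\ B(t,x-c),\ p(t,x-c)-x\cdot c''\big).
\end{equation}
We use cylindrical coordinates $(r,\vartheta,z)$ about the $x_3$-axis. The dilation \eqref{dilation} does not change frequencies, and it fixes the rigid rotation $(Jx,0,r^2/2)$.

We regard axisymmetric functions as functions of $s=r^2$ and $z$. The gradient in $\RR^3$ and the Grad--Shafranov operator then satisfy
\[
|\nabla\psi|^2=4s\psi_s^2+\psi_z^2,\qquad
\Delta^*\psi:=\psi_{rr}-\frac1r\psi_r+\psi_{zz}=4s\psi_{ss}+\psi_{zz}.
\]
The next lemma is the incompressible form of the classical Grad--Shafranov equation with toroidal rotation; compare \cite{MP}.

\begin{lemma}\label{GS}
Let $\psi,F,\Omega,\Pi$ be smooth functions on $\{s>0\}$ such that $dF\wedge d\psi=d\Omega\wedge d\psi=0$ and
\begin{equation}\label{GSeq}
\frac1s\big(\Delta^*\psi\,d\psi+F\,dF\big)+s\,\Omega\,d\Omega+d\Pi=0 .
\end{equation}
Then
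\begin{equation}\label{ansatz}
u=\Omega\,Jx,\qquad B=\nabla\psi\times\nabla\vartheta+F\nabla\vartheta,\qquad p=\Pi+\tfrac12s\Omega^2+\tfrac12|B|^2
\end{equation}
is a stationary solution of \eqref{mhd} in $\{r>0\}$.
\end{lemma}

\begin{proof}
Both fields are divergence-free. Since $Jx=s\nabla\vartheta$ and $|\nabla\vartheta|^2=1/s$, we have $u\times B=\Omega\nabla\psi$. This field is curl-free, which is the induction equation. Next, $\curl B=-\Delta^*\psi\,\nabla\vartheta+\nabla F\times\nabla\vartheta$. As $\nabla F$ and $\nabla\psi$ are parallel,
\[
B\cdot\nabla B-\tfrac12\nabla|B|^2=\curl B\times B=-\frac1s\big(\Delta^*\psi\,\nabla\psi+F\nabla F\big).
\]
Finally $u\cdot\nabla u=-\frac12\Omega^2\nabla s$. With these formulas the momentum equation becomes \eqref{GSeq}.
\end{proof}

\section{Existence of stationary and uniformly rotating solutions}\label{steady}

\subsection{Main results for stationary solutions}

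\begin{theorem}\label{rotors}
For each $\delta\in(0,\frac12)$ and each sign $\pm$, there are a smooth axisymmetric stationary solution $X_\pm=(u_\pm,B_\pm,p_\pm)$ of \eqref{mhd} in $\RR^3$ and axisymmetric sets
\[
\emptyset\ne C_\pm\subset K_\pm\subset\{|r^2-1|<\delta,\ |z|<\delta\},
\]
with $C_\pm$ open and $K_\pm$ compact, such that $u_\pm$ is everywhere a multiple of $Jx$, $B_\pm\not\equiv0$, and
\[
X_+=\begin{cases}(Jx,\,0,\,\frac12r^2+\mathrm{const})&\text{in }C_+,\\ (0,\,0,\,0)&\text{outside }K_+,\end{cases}
\qquad
X_-=\begin{cases}(0,\,0,\,\mathrm{const})&\text{in }C_-,\\ (Jx,\,0,\,\frac12r^2)&\text{outside }K_-.\end{cases}
\]
\end{theorem}

We call $X_+$ a rotor and $X_-$ an anti-rotor. Before constructing them, we deduce Theorem~\ref{thmA}.

\begin{proof}[Proof of Theorem~\ref{thmA}]
Gavrilov's theorem \cite{Gavrilov} states that there are a nonzero field $b\in C_c^\infty(\RR^3;\RR^3)$ and a smooth function $\varpi$ with
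\begin{equation}\label{gav}
b\cdot\nabla b+\nabla\varpi=0,\qquad\Div b=0 .
\end{equation}
The function $\varpi$ is constant outside a ball, and we take this constant to be zero. Equation \eqref{gav} is preserved by rigid motions, by dilations and by $(b,\varpi)\mapsto(\mu b,\mu^2\varpi)$.

By \eqref{dilation} and a choice of origin, we may assume that we have a rotor with $K_+\subset O$. For $n\ge2$, choose a closed ball in $C_+$ that lies in a sector about the $x_3$-axis of opening less than $\pi/n$. Take a nonzero solution of \eqref{gav} supported in this ball, and let $(b_n,\varpi_n)$ be the sum of its $n$ images under the rotations by multiples of $2\pi/n$. The images have disjoint supports, so $(b_n,\varpi_n)$ solves \eqref{gav}. We choose the amplitude so small that $\|(b_n,\varpi_n)\|_{C^n}\le1/n$. With $\nu=2\pi/(nT)$, set
\begin{equation}\label{rotating}
u_n=\nu u_+,\qquad B_n=\nu B_++e^{\nu tJ}b_n(e^{-\nu tJ}x),\qquad p_n=\nu^2p_+-\varpi_n(e^{-\nu tJ}x).
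\end{equation}
Outside a fixed compact subset of $C_+$, this is the rotor rescaled by \eqref{amplitude}. In $C_+$ we have $u_n=\nu Jx$ and $B_+=0$, so
\[
\pa_tB_n+u_n\cdot\nabla B_n=\nu JB_n=B_n\cdot\nabla u_n .
\]
The momentum equation in $C_+$ is the difference of the equation for the rigid rotation and a rotated copy of \eqref{gav}. Thus \eqref{rotating} solves \eqref{mhd}. It is supported in $K_+$, and it tends to zero in every $C^k$ as $n\to\infty$.

A number $t_0$ is a period exactly when the rotation by the angle $\nu t_0$ preserves $b_n$. The angles that preserve $b_n$ form a closed subgroup of $\TT$ containing $2\pi/n$. If this subgroup were not generated by $2\pi/n$, it would contain an angle in $(0,\pi/n]$. Then $\supp b_n$ would meet every closed sector of opening $\pi/n$, which is false by construction. Hence the least period is $2\pi/(n\nu)=T$.
\end{proof}

\begin{corollary}\label{compressible}
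Let $\gamma>1$ and $P_\infty>0$. For large $n$, the fields $(u_n,B_n)$ in \eqref{rotating}, together with $\rho\equiv1$ and $P=P_\infty+p_n-\frac12|B_n|^2>0$, solve the compressible ideal MHD system
\begin{gather*}
\pa_t\rho+\Div(\rho u)=0,\qquad \rho(\pa_tu+u\cdot\nabla u)+\nabla P=\curl B\times B,\\
\pa_tB=\curl(u\times B),\qquad \Div B=0,\qquad \pa_tP+u\cdot\nabla P+\gamma P\Div u=0 .
\end{gather*}
\end{corollary}

\begin{proof}
Only the identity $\pa_tP+u_n\cdot\nabla P=0$ needs to be checked. In $C_+$, the function $P$ depends only on $e^{-\nu tJ}x$ and $u_n=\nu Jx$. Outside a compact subset of $C_+$, it is stationary and axisymmetric, and $u_n$ is a multiple of $Jx$.
\end{proof}

\subsection{Proof of Theorem~\ref{rotors}}

Fix $\delta$ and the sign. We look for a function $\varphi(s,z)$ with $\varphi_s=q(s,\varphi)$ and $|\nabla\varphi|^2=Q(s,\varphi)$, where
\[
q(s,\tau)=q_0(\tau)+q_1(\tau)s+q_2(\tau)s^2,\qquad Q(s,\tau)=Q_0(\tau)+Q_1(\tau)s+Q_2(\tau)s^2 .
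\]
Such a function satisfies $\varphi_z^2=D(s,\varphi)$, with
\[
D:=Q-4sq^2 .
\]
A dot will denote $\pa_\tau$. The equality of the mixed derivatives of $\varphi$ leads to
\begin{equation}\label{compat}
D_s+q\dot D-2\dot qD=0 .
\end{equation}
When we substitute the definition of $D$, the two terms $8sq^2\dot q$ cancel, and \eqref{compat} becomes
\begin{equation}\label{ode}
q\dot Q-2Q\dot q=4q^2+8sqq_s-Q_s .
\end{equation}
Both sides are polynomials in $s$ of degree at most four. We therefore have five ordinary differential equations for six unknown functions of $\tau$.

\subsubsection{Step 1: Solving the compatibility equation}

\begin{lemma}\label{odelemma}
Let $I=[1-\delta,1+\delta]$. There are $\tau_0>0$ and smooth functions $q_j,Q_j$ on $(-\tau_0,\tau_0)$ such that \eqref{compat} holds and the following conditions are satisfied.
\begin{itemize}
\item[(i)] $Q_0<0$, $Q_2<0$ and $\pm q_2>0$.
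\item[(ii)] For each $\tau$, the function $D(\cdot,\tau)$ has exactly two zeros $s_1(\tau)<s_2(\tau)$ in $I$. They are simple, they lie in the interior of $I$, and $D>0$ between them.
\item[(iii)] At $\tau=0$, the function $q$ is strictly increasing on $I$, and
\[
\int_{s_1}^{s_2}\frac{q}{\sqrt D}\,ds=0,\qquad\int_{s_1}^{s_2}\frac{|q|}{\sqrt D}\,ds<\delta .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We first choose the data at $\tau=0$. Put $\sigma=(s-1)/\delta$ and $\kappa=\pm\frac14$. For $|\beta|\le\frac14$ and $\ep>0$, let
\[
Q=1-\sigma^2,\qquad q=\ep m(\sigma),\qquad m(\sigma)=\sigma-\beta+\kappa\sigma^2 .
\]
Then $Q_0=1-\delta^{-2}$, $Q_2=-\delta^{-2}$ and $q_2=\ep\kappa\delta^{-2}$, so (i) holds. We also have
\[
m(-1)\le-\tfrac12,\qquad m(1)\ge\tfrac12,\qquad\text{and}\qquad m'\ge\tfrac12,\quad |m|\le\tfrac32\quad\text{on }[-1,1].
\]
In particular, $q$ is strictly increasing on $I$ and has no common root with $Q$.

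For small $\ep$, uniformly in $\beta$, the function
\[
D=1-\sigma^2-4\ep^2(1+\delta\sigma)m(\sigma)^2
\]
is positive at $\sigma=0$, is negative at $\sigma=\pm1$, and satisfies $D_{\sigma\sigma}=-2+O(\ep^2)<0$ on $[-1,1]$. This gives (ii) at $\tau=0$. The two zeros $\sigma_1=-1+O(\ep^2)$ and $\sigma_2=1+O(\ep^2)$ depend continuously on $\beta$. On $[\sigma_1,\sigma_2]$ we can write $D=(\sigma-\sigma_1)(\sigma_2-\sigma)E$. Here $-E$ is a second divided difference of $D$, so $E$ is continuous in $(\sigma,\beta)$ and $E=1+O(\ep^2)$. The substitution $2\sigma=\sigma_1+\sigma_2+(\sigma_2-\sigma_1)\cos y$ gives
\[
\int_{\sigma_1}^{\sigma_2}\frac{m}{\sqrt D}\,d\sigma=\int_0^\pi\frac{m}{\sqrt E}\,dy=\pi\Big(\frac\kappa2-\beta\Big)+O(\ep^2).
\]
This quantity is continuous in $\beta$. Since $|\kappa/2|=\frac18$, it has opposite signs at $\beta=-\frac14$ and $\beta=\frac14$ when $\ep$ is small. The same substitution shows that $\int_{s_1}^{s_2}|q|D^{-1/2}ds\le5\ep\delta$ for small $\ep$. We fix such an $\ep<\frac15$ and then choose $\beta$ so that the first integral vanishes. This gives (iii).

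Now let $\mathcal P_n$ be the space of real polynomials in $s$ of degree at most $n$, identified with $\RR^{n+1}$. Consider the linear map
\[
L_{q,Q}:\mathcal P_2\times\mathcal P_2\to\mathcal P_4,\qquad L_{q,Q}(f,g)=qg-2Qf .
\]
Our initial polynomials are coprime and have degree exactly two. If $qg=2Qf$, then $q$ divides $f$, so the kernel of $L_{q,Q}$ is the line spanned by $(q,2Q)$. By counting dimensions, $L=L_{q,Q}$ is onto. It remains onto for nearby $(q,Q)$, and its right inverse $L^{\mathsf T}(LL^{\mathsf T})^{-1}$ depends smoothly on $(q,Q)$. The system
\[
(\dot q,\dot Q)=L^{\mathsf T}(LL^{\mathsf T})^{-1}\big(4q^2+8sqq_s-Q_s\big)
\]
thus has a smooth local solution with our initial data, and this solution satisfies \eqref{ode}. Conditions (i) and (ii) are open, so they persist for small $|\tau|$.
\end{proof}

\subsubsection{Step 2: Closed level curves}

\begin{lemma}\label{philemma}
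There are $\eta\in(0,\tau_0/2)$, a closed topological annulus $A\subset\{|s-1|<\delta,\ |z|<\delta\}$ and a smooth function $\varphi:A\to[-2\eta,2\eta]$ with the following properties. The level sets of $\varphi$ are nested Jordan curves, $\varphi=-2\eta$ on the inner boundary of $A$, $\varphi=2\eta$ on the outer boundary, and
\begin{equation}\label{phieq}
|\nabla\varphi|^2=Q(s,\varphi),\qquad\Delta^*\varphi=4s\,q_s(s,\varphi)+\tfrac12\dot Q(s,\varphi).
\end{equation}
\end{lemma}

\begin{proof}
By (ii), the set
\[
\Sigma=\{(s,\tau,v):\ |s-1|<\delta,\ |\tau|<\tau_0,\ v^2=D(s,\tau)\}
\]
is a smooth cylinder, fibered by the circles $\Sigma_\tau$ on which $\tau$ is constant. On $\Sigma\cap\{v\ne0\}$ we define the one-form
\[
\alpha=\frac{d\tau-q\,ds}{v}.
\]

We claim that $\alpha$ extends to a smooth exact form on $\Sigma$. Differentiating $v^2=D$ and using \eqref{compat}, we find
\[
2v\,dv=\dot D\,(d\tau-q\,ds)+2\dot qv^2\,ds .
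\]
At a point with $v=0$, we have $D_s\neq0$ by (ii) and $D_s=-q\dot D$ by \eqref{compat}, so $\dot D\ne0$. Near such a point, $(s,v)$ are coordinates on $\Sigma$ and
\begin{equation}\label{alpha2}
\alpha=\frac{2\,(dv-\dot qv\,ds)}{\dot D},
\end{equation}
which is smooth. Where $v\ne0$, we use $(s,\tau)$ as coordinates and compute
\[
d\alpha=\Big(\pa_s\frac1v+\pa_\tau\frac qv\Big)\,ds\wedge d\tau=-\frac{D_s+q\dot D-2\dot qD}{2v^3}\,ds\wedge d\tau=0 .
\]
By continuity, $\alpha$ is closed on $\Sigma$. Up to sign, its integral over $\Sigma_0$ is $2\int_{s_1}^{s_2}qD^{-1/2}ds$, which vanishes by (iii). Hence $\alpha=dz$ for a smooth function $z$ on $\Sigma$. We normalize it by $z(s_1(0),0,0)=0$.

The map $\Phi=(s,z):\Sigma\to\RR^2$ is a local diffeomorphism. Indeed, $ds\wedge dz=v^{-1}ds\wedge d\tau$ where $v\ne0$, and by \eqref{alpha2} we have $ds\wedge dz=2\dot D^{-1}ds\wedge dv$ near $v=0$. On $\Sigma_0$,
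\[
z=\operatorname{sgn}(v)\,Z(s),\qquad Z(s)=-\int_{s_1}^{s}\frac{q}{\sqrt D}\,ds' .
\]
By (iii), the function $q(\cdot,0)$ changes sign exactly once in $(s_1,s_2)$, from negative to positive, and $Z(s_2)=0$. Therefore $0<Z<\delta$ on $(s_1,s_2)$. It follows that $\Phi$ is injective on $\Sigma_0$ and maps it into the rectangle $\{|s-1|<\delta,\ |z|<\delta\}$.

A local diffeomorphism that is injective on a compact set is injective on a neighborhood of that set. So, for small $\eta$, the map $\Phi$ embeds $\Sigma\cap\{|\tau|\le2\eta\}$ onto an annulus $A$ in the rectangle. Let $\varphi=\tau\circ\Phi^{-1}$. The identity $d\tau=q\,ds+v\,dz$ says that
\[
\varphi_s=q(s,\varphi),\qquad\varphi_z=v,\qquad\varphi_z^2=D(s,\varphi).
\]
At the rightmost point of the curve $\{\varphi=0\}$ we have $\varphi_s=q>0$, so $\varphi$ increases outward.

The first equation in \eqref{phieq} is the definition of $D$. For the second, we differentiate $\varphi_z^2=D(s,\varphi)$ in $z$. This gives $\varphi_{zz}=\frac12\dot D$ on the dense set where $v\ne0$, and hence everywhere. Consequently
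\[
\Delta^*\varphi=4s(q_s+q\dot q)+\tfrac12(\dot Q-8sq\dot q)=4sq_s+\tfrac12\dot Q. \qedhere
\]
\end{proof}

\subsubsection{Step 3: Localization}

Extend $\varphi$ to the half-plane $\{s>0\}$ by $-2\eta$ in the region enclosed by $A$ and by $2\eta$ in the region outside $A$. If $f\in C^\infty(\RR)$ is constant on $(-\infty,-\eta]$ and on $[\eta,\infty)$, then $f(\varphi)$ is smooth in the whole half-plane. Let
\begin{equation}\label{chi}
\chi(\tau)=\begin{cases}\chi_0\exp\big(-1/(\eta^2-\tau^2)\big),&|\tau|<\eta,\\0,&|\tau|\ge\eta,\end{cases}
\end{equation}
where the constant $\chi_0>0$ is fixed by the condition $16\int\chi^2|q_2|\,d\tau=1$. Products containing $\chi$ are understood to vanish for $|\tau|\ge\eta$. We define the following functions of $\tau\in\RR$:
\begin{gather*}
\psi=-\int_\tau^\infty\chi,\qquad F=\chi\sqrt{-Q_0},\qquad\Pi=-\tfrac12\chi^2Q_1+4\int_\tau^\infty\chi^2q_1,\\[2pt]
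\Omega=\begin{cases}
\Big(-\chi^2Q_2+16\displaystyle\int_\tau^\infty\chi^2|q_2|\Big)^{1/2}&\text{for the sign }+,\\[10pt]
\Big(-\chi^2Q_2+16\displaystyle\int_{-\infty}^\tau\chi^2|q_2|\Big)^{1/2}&\text{for the sign }-.
\end{cases}
\end{gather*}
By (i), they are all real. The first three are clearly smooth, and $\Omega$ is smooth by Lemma~\ref{sqrt}. All four are constant on each of the half-lines $\tau\le-\eta$ and $\tau\ge\eta$. Since $|q_2|=\pm q_2$, for both signs we have
\begin{equation}\label{profiles}
\pa_\tau\big(F^2+\chi^2Q_0\big)=0,\qquad
\pa_\tau\big(\Pi+\tfrac12\chi^2Q_1\big)=-4\chi^2q_1,\qquad
\pa_\tau\big(\Omega^2+\chi^2Q_2\big)=-16\chi^2q_2 .
\end{equation}

We now evaluate these functions at $\tau=\varphi(s,z)$ and check the hypotheses of Lemma~\ref{GS}. They are trivial where $|\varphi|>\eta$. In the interior of $A$, all four differentials are multiples of $d\varphi$, and \eqref{phieq} gives
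\[
\chi\,\Delta^*\psi=\chi^2\Delta^*\varphi+\chi\dot\chi\,|\nabla\varphi|^2=4\chi^2(q_1s+2q_2s^2)+\tfrac12\pa_\tau(\chi^2Q).
\]
The left-hand side of \eqref{GSeq} is therefore $d\varphi$ times
\[
\frac1{2s}\pa_\tau\big(F^2+\chi^2Q_0\big)+\Big[\pa_\tau\big(\Pi+\tfrac12\chi^2Q_1\big)+4\chi^2q_1\Big]+\frac s2\Big[\pa_\tau\big(\Omega^2+\chi^2Q_2\big)+16\chi^2q_2\Big],
\]
which vanishes by \eqref{profiles}. Thus \eqref{ansatz} defines a smooth stationary solution $X_\pm$ in $\{r>0\}$.

Let $C_\pm$ and $K_\pm$ be the solids of revolution $\{\varphi<-\eta\}$ and $\{\varphi\le\eta\}$. In $C_\pm$ and outside $K_\pm$, we have $B=0$ and $\Pi$ is constant, with $\Pi=0$ outside $K_\pm$. For the sign $+$, we have $\Omega=1$ in $C_+$ and $\Omega=0$ outside $K_+$. For the sign $-$, these two values are exchanged. This gives the formulas in Theorem~\ref{rotors}, which also show that $X_\pm$ extends smoothly across the axis. Finally, $B_\pm\not\equiv0$ because $F\not\equiv0$. \qed

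\section{Existence of quasi-periodic solutions with prescribed motion}\label{moving}

\subsection{Main results for quasi-periodic solutions}

Fix $N\ge1$ and $\omega\in\RR^N$, and write $\pa_\omega=\omega\cdot\nabla_\theta$. An \emph{$\omega$-solution} is a smooth triple $X=(u,B,p)$ on $\TT^N\times\RR^3$ that satisfies \eqref{mhd} with $\pa_\omega$ in place of $\pa_t$. Equivalently, $X(\theta+\omega t,x)$ solves \eqref{mhd} for each $\theta$. For a smooth map $c:\TT^N\to\RR^3$, the transform \eqref{galilei} acts on $\omega$-solutions, with $\pa_\omega c$ and $\pa_\omega^2c$ in place of $c'$ and $c''$.

A \emph{$(c,R)$-carrier} is a compactly supported $\omega$-solution such that
\begin{equation}\label{carrier}
u=\pa_\omega c,\qquad B=0,\qquad\nabla p=-\pa_\omega^2c\qquad\text{for }|x-c(\theta)|<R .
\end{equation}

\begin{theorem}\label{carriers}
For every trigonometric polynomial $c:\TT^N\to\RR^3$ and every $R>0$, there is a $(c,R)$-carrier.
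\end{theorem}

A carrier lets us apply $\mathcal G_c$ to a compactly supported solution without disturbing the fluid at infinity.

\begin{lemma}\label{insert}
Let $X$ be a $(c,R)$-carrier and let $Y$ be an $\omega$-solution with compact support in $\TT^N\times\BB_R$. Then
\begin{equation}\label{sum}
X(\theta,x)+Y(\theta,x-c(\theta))
\end{equation}
is a compactly supported $\omega$-solution. If in addition $Y$ is a $(\tilde c,\tilde R)$-carrier with $\tilde R+\max|\tilde c|\le R$, then \eqref{sum} is a $(c+\tilde c,\tilde R)$-carrier.
\end{lemma}

\begin{proof}
On the open set $\{|x-c(\theta)|<R\}$, the triple \eqref{sum} agrees with $\mathcal G_cY$ up to a function of $\theta$ added to the pressure. On the open set $\{(\theta,x-c(\theta))\notin\supp Y\}$, it agrees with $X$. These two sets cover $\TT^N\times\RR^3$, which proves the first claim. For the second, note that $|x-c-\tilde c|<\tilde R$ implies $|x-c|<R$, and add the identities \eqref{carrier} for $X$ and $Y$.
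\end{proof}

\subsection{Circular motions}

By a \emph{circular motion} we mean a map
\begin{equation}\label{circle}
c(\theta)=a\cos(k\cdot\theta)+a'\sin(k\cdot\theta),\qquad k\in\ZZ^N,\quad a\cdot a'=0,\quad|a|=|a'|>0 .
\end{equation}

\begin{prop}\label{circular}
For every circular motion $c$ and every $R>0$, there is a $(c,R)$-carrier that depends on $\theta$ only through $k\cdot\theta$. If $k\cdot\omega\ne0$, its magnetic field satisfies
\begin{equation}\label{moment}
\int_{\RR^3}x\,|B(\theta,x)|^2\,dx=y+Mc(\theta)
\end{equation}
for some constants $y\in\RR^3$ and $M>0$.
\end{prop}

\begin{proof}
After a rotation of $\RR^3$, we may assume that $a\cdot e_3=0$ and $a'=Ja$. With $\nu=k\cdot\omega$, we then have
\[
c\cdot e_3=0,\qquad|c|=|a|,\qquad\pa_\omega c=\nu Jc,\qquad\pa_\omega^2c=-\nu^2c .
\]

Take a rotor $X_+$ from Theorem~\ref{rotors}. Its core $C_+$ contains a neighborhood of some circle $\{r=r_0,\ z=z_0\}$. Take an anti-rotor with parameter $\delta$, dilate it by $r_0$ as in \eqref{dilation}, and translate it by $z_0e_3$. If $\delta$ is small enough, the result $X_-$ satisfies $K_-\subset C_+$. Next dilate $X_+$ and $X_-$ by a common large factor, so that
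\[
\dist(K_-,\RR^3\setminus C_+)>|a|\qquad\text{and}\qquad x_0+\BB_R\subset C_-\quad\text{for some }x_0 .
\]
These operations preserve the two formulas for $X_\pm$ in Theorem~\ref{rotors}. Let $X_\pm^\nu=(\nu u_\pm,\nu B_\pm,\nu^2p_\pm)$. These are stationary solutions, and hence $\omega$-solutions.

For $x\notin K_-+c(\theta)$, writing $x_h=(x_1,x_2,0)$, we have
\begin{align*}
\mathcal G_cX_-^\nu&=\Big(\nu J(x-c)+\nu Jc,\ \ 0,\ \ \tfrac12\nu^2|x_h-c|^2+\nu^2x\cdot c\Big)\\
&=\Big(\nu Jx,\ \ 0,\ \ \tfrac12\nu^2r^2+\tfrac12\nu^2|a|^2\Big).
\end{align*}
After we add a constant to its pressure, $\mathcal G_cX_-^\nu$ therefore agrees with $X_+^\nu$ for $x\in C_+\setminus(K_-+c(\theta))$. Since $K_-+c(\theta)\subset C_+$ for all $\theta$, the open sets $\{x\in C_+\}$ and $\{x\notin K_-+c(\theta)\}$ cover $\TT^N\times\RR^3$. Hence
\[
X=\begin{cases}\mathcal G_cX_-^\nu&\text{for }x\in C_+,\\ X_+^\nu&\text{for }x\notin K_-+c(\theta)\end{cases}
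\]
is a well-defined $\omega$-solution. It is supported in $\TT^N\times K_+$, and it satisfies the three identities in \eqref{carrier} for $x\in C_-+c(\theta)$. So $X(\theta,x+x_0)$ is a $(c,R)$-carrier.

The magnetic field of this carrier is $\nu B_+(x+x_0)+\nu B_-(x+x_0-c(\theta))$. The two terms have disjoint supports, so \eqref{moment} holds with $M=\nu^2\int|B_-|^2\,dx$.
\end{proof}

\subsection{General motions}

\begin{proof}[Proof of Theorem~\ref{carriers}]
Given $a\ne0$, choose $a'$ orthogonal to $a$ and of the same length. With $\phi=k\cdot\theta$,
\begin{align*}
2a\cos\phi&=(a\cos\phi+a'\sin\phi)+(a\cos\phi-a'\sin\phi),\\
2a\sin\phi&=(a'\cos\phi+a\sin\phi)+(-a'\cos\phi+a\sin\phi).
\end{align*}
Thus $c$ is a finite sum of circular motions, and we argue by induction on their number. The zero solution is a $(0,R)$-carrier. Suppose that $c=c_1+\tilde c$, where $c_1$ is circular, and that $Y$ is a $(\tilde c,R)$-carrier. Choose $R'\ge R+\max|\tilde c|$ so large that $\supp Y\subset\TT^N\times\BB_{R'}$. Proposition~\ref{circular} gives a $(c_1,R')$-carrier $X$. By Lemma~\ref{insert}, $X(\theta,x)+Y(\theta,x-c_1(\theta))$ is a $(c,R)$-carrier.
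\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $X=(u^0,B^0,p^0)$ be a carrier of radius $R$ for the trigonometric polynomial $\sum_j(a_j\cos\theta_j+b_j\sin\theta_j)$. Apply Lemma~\ref{insert} with $Y=(w,w,0)$ and set $\theta=\omega t$. This proves the first statement.

For the second, take $N=1$, $\omega=2\pi/T$ and $c(t)=e_1\sin\omega t$. The carrier does not depend on $w$. Let $\Lambda_0=\max(\|u^0\|_{L^\infty},\|B^0\|_{L^\infty})$. By rotating a nonzero $w$ and multiplying it by a constant, we arrange that $\Lambda:=\max|w|>\Lambda_0$ and that $w=\Lambda e_1$ at some point. Since $c'(0)=\omega e_1$ and $c'(T/4)=0$,
\[
\|u(0)\|_{L^\infty}\ge\Lambda+\omega,\qquad\|u(T/4)\|_{L^\infty}=\Lambda .
\]
Moreover, $\{|B(t)|>\Lambda_0\}=c(t)+\{|w|>\Lambda_0\}$, and the set $\{|w|>\Lambda_0\}$ is nonempty and bounded. So every period of $B$ is a period of $c$, and the least period of the solution is $T$.
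\end{proof}

\subsection{Invariant tori}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $c_j(\theta)=(\cos\theta_j,\sin\theta_j,0)$ and $X_0=0$. We construct inductively $(c_1+\dots+c_j,1)$-carriers $X_j=(u_j,B_j,p_j)$ that depend only on $\theta_1,\dots,\theta_j$ and $x$. Given $X_{j-1}$, choose $R_j\ge j$ with $\supp X_{j-1}\subset\TT^N\times\BB_{R_j}$. Let $Z_j$ be the $(c_j,R_j+2)$-carrier from Proposition~\ref{circular}, and set
\begin{equation}\label{nest}
X_j(\theta,x)=Z_j(\theta_j,x)+X_{j-1}(\theta,x-c_j(\theta)).
\end{equation}
By Lemma~\ref{insert}, $X_j$ has the required properties. In particular, $X_N$ satisfies (a), and it satisfies (c) with $\lambda=1$.

We turn to (b). The magnetic field of $Z_j$ vanishes in $\BB_{R_j+1}$, while the second term in \eqref{nest} is supported in this ball. Since $\omega_j\neq0$, \eqref{moment} gives
\begin{equation}\label{phase}
\int_{|x|\ge R_j+1}x\,|B_j(\theta,x)|^2\,dx=y_j+M_j(\cos\theta_j,\sin\theta_j,0),\qquad M_j>0 .
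\end{equation}
Hence the field $B_j(\theta,\cdot)$ determines $\theta_j$. By \eqref{nest}, it then determines $B_{j-1}(\theta,\cdot)$. Descending from $j=N$, we see that $\theta\mapsto B_N(\theta,\cdot)$ is injective.

Similarly, suppose that $\xi\cdot\nabla_\theta B_j(\theta,\cdot)=0$ for some $\theta\in\TT^N$ and $\xi\in\RR^N$. Differentiating \eqref{phase} gives $\xi_j=0$, and differentiating \eqref{nest} then gives $\xi\cdot\nabla_\theta B_{j-1}(\theta,\cdot)=0$. Descending again, we find that $\theta\mapsto B_N(\theta,\cdot)$ is an immersion. Since $X_N$ is smooth and compactly supported and $\TT^N$ is compact, (b) follows.

Finally, the dilation \eqref{dilation} with small $\lambda$, followed by a translation, moves the support into $O$ and does not change $\omega$.
\end{proof}

\subsection{Breathers in a uniform magnetic field}

\begin{proof}[Proof of Theorem~\ref{thmD}]
Let $(\tilde u,\tilde B,\tilde p)$ be a non-stationary periodic solution from Theorem~\ref{thmB}, and choose $R$ so that it is supported in a compact subset of $\BB_R$. Take $\zeta\in C_c^\infty(\RR^3)$ with $\zeta=1$ on $\BB_R$, and put
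\[
W=e_3-\tfrac12\curl(\zeta Jx).
\]
This field is divergence-free. It vanishes on $\BB_R$ and equals $e_3$ outside a compact set. The triple $(W+\tilde u,W+\tilde B,\tilde p)$ agrees near each point either with $(W,W,0)$ or with $(\tilde u,\tilde B,\tilde p)$, so it solves \eqref{mhd}. We apply \eqref{galilei} with $c(t)=-te_3$ and obtain a solution of the stated form, with
\[
V=(W-e_3+\tilde u,\ W-e_3+\tilde B).
\]

By \eqref{mhd}, the field $\tilde u-\tilde B$ is transported by $\tilde u+\tilde B$ up to a gradient, so its $L^2$ norm is constant in time. This constant is positive, since $\tilde u\equiv\tilde B$ would give $\pa_t\tilde u=\pa_t\tilde B=0$. Therefore
\[
u-(B-e_3)=(\tilde u-\tilde B)(t,x+te_3)
\]
has constant positive $L^2$ norm and is supported in $-te_3+\BB_R$. On the other hand, an $L^2$ solution of the linear Alfv\'en system satisfies $u-b=f(x-te_3)$ for some $f\in L^2$. The norm of this function on $-te_3+\BB_R$ tends to zero as $t\to\pm\infty$, which proves the last claim.
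\end{proof}

\appendix
\section{Appendix}

\subsection{A smooth square root}

\begin{lemma}\label{sqrt}
Let $\chi$ be as in \eqref{chi}, and let $f,g$ be smooth and positive on $[-\eta,\eta]$. Then
\[
\Big(\chi^2f+\int_\tau^\infty\chi^2g\Big)^{1/2}\qquad\text{and}\qquad\Big(\chi^2f+\int_{-\infty}^\tau\chi^2g\Big)^{1/2}
\]
are smooth functions of $\tau\in\RR$.
\end{lemma}

\begin{proof}
Since $\chi$ is even, the reflection $\tau\mapsto-\tau$ reduces the second function to one of the first kind. The radicand of the first function is smooth on $\RR$, positive for $\tau<\eta$ and zero for $\tau\ge\eta$. So only the point $\tau=\eta$ needs attention. On $[0,\eta)$ the function equals $\chi\sqrt{f+h}$, where
\[
h(\tau)=\chi(\tau)^{-2}\int_\tau^\eta\chi^2g .
\]
As $\chi$ decreases on this interval, $0\le h\le\eta\max g$. Also,
\[
h'=-g+\frac{4\tau}{(\eta^2-\tau^2)^2}\,h .
\]
By induction, each derivative of $h$ is bounded by a constant times a negative power of $\eta-\tau$. The same holds for $\sqrt{f+h}$, because $f+h\ge\min f>0$. Each derivative of $\chi$ vanishes at $\eta$ faster than any power of $\eta-\tau$. Hence $\chi\sqrt{f+h}$ and all its derivatives tend to zero as $\tau\uparrow\eta$.
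\end{proof}

\end{document}
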